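\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\WW}{\mathcal W}
\newcommand{\HS}{\textup{HS}}
\newcommand{\lin}{\textup{lin}}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\g}{\gamma}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\nb}{\nabla}
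\newcommand{\dt}{\partial_t}
\newcommand{\cj}{\overline}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Unique ergodicity of the energy-critical SNLS on $\T^3$]
{Unique ergodicity of the weakly damped energy-critical stochastic nonlinear Schr\"odinger equation on the three-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing quintic stochastic nonlinear Schr\"odinger equation on $\T^3$ with a linear damping and an additive noise that is white in time and acts on every Fourier mode. For every positive value of the damping, we prove that the equation has exactly one invariant probability measure on the energy space, and that this measure attracts the law of every solution. The main step is deterministic: in unit time, concentration can climb only a number of dyadic frequency scales that is polynomial in the energy. To our knowledge, this is the first ergodicity result for an energy-critical Schr\"odinger equation.
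\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stochastic nonlinear Schr\"odinger equation}
We study the long-time behavior of the damped stochastic nonlinear Schr\"odinger equation (SNLS)
\begin{equation}\label{SNLS}
\begin{cases}
i\dt u+\Delta u+i\g u=|u|^4u+\phi\xi\\
u|_{t=0}=u_0,
\end{cases}
\qquad (t,x)\in\R_+\times\T^3 .
\end{equation}
Here $\T^3=(\R/2\pi\Z)^3$, $\g>0$, $\xi$ is a complex space-time white noise, and $\phi$ is a Fourier multiplier with symbol $\phi_n$. The noise injects energy and the damping removes it. We ask whether they balance at a single statistical equilibrium.

The quintic power is energy-critical in three dimensions. For the deterministic equation, global well-posedness in the energy space is due to Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT08} on $\R^3$, and to Herr-Tataru-Tzvetkov \cite{HTT11} (small data) and Ionescu-Pausader \cite{IP12} (large data) on $\T^3$. With an additive noise and $\g=0$, it was proved by Oh-Okamoto \cite{OO20} on $\R^d$ and by Li-Okamoto-Tao \cite{LOT24} on $\T^3$. The last work, which assumes $\phi\in\HS(L^2;H^1)$, is our starting point.

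The ergodic theory of SNLS has so far been developed for subcritical powers. Debussche-Odasso \cite{DO05} proved mixing for the cubic equation on an interval, and Nersesyan-Pan \cite{NP26} treated the real line. Liu-Lu-Shi \cite{LLS26} proved polynomial mixing for the cubic equation on $\T^3$ with a degenerate noise. See \cite{BFZ23,NS25} for large damping and \cite{CXZ26,CXZZ25} for bounded noise in one dimension.

For white noise and small damping, these arguments need moment bounds on the rate at which nearby solutions separate. In \cite{LLS26}, for example, the logarithm of the amplification factor is bounded by a polynomial of the energy. For \eqref{SNLS} this logarithm is governed by a critical space-time norm. The bound on that norm in \cite{CKSTT08} is a tower of exponentials in the energy, and the one in \cite{IP12} is not explicit. Since a white noise produces arbitrarily large energies, one has to rule out that rare large excursions keep the memory of the initial data alive.

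\subsection{Main result}
We assume that, for some $s\in(1,2)$ and $c,\sigma>0$,
\begin{equation}\label{noise}
\phi\in\HS(L^2(\T^3);H^s(\T^3))\qquad\text{and}\qquad|\phi_n|\ge c\jb n^{-\sigma}\quad(n\in\Z^3).
\end{equation}
This covers $\phi=c\jb\nb^{-\sigma}$ for all $\sigma>\frac52$, which is exactly the range in which this operator belongs to $\HS(L^2;H^1)$. Put $S(t)=e^{it\Delta}$, $S_\g(t)=e^{-\g t}S(t)$ and $\NN(u)=|u|^4u$. A solution to \eqref{SNLS} is an adapted process with paths in $C(\R_+;H^1)\cap L^4_{\rm loc}(\R_+;L^\infty)$ such that
\[
u(t)=S_\g(t)u_0-i\int_0^tS_\g(t-t')\NN(u(t'))dt'+\Psi(t),\qquad
\Psi(t):=-i\int_0^tS_\g(t-t')\phi\,dW(t'),
\]
where $W$ is the cylindrical Wiener process with $\dt W=\xi$.

\begin{theorem}\label{Th}
Let $\g>0$ and assume \eqref{noise}. Then \eqref{SNLS} has a unique global solution for every $u_0\in H^1(\T^3)$, and the following statements hold.

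\noindent\textup{(i)} There is exactly one invariant probability measure $\mu$ on $H^1(\T^3)$. It has full support and finite moments of all orders.

\noindent\textup{(ii)} For every $u_0\in H^1(\T^3)$, the law of $u(t)$ converges to $\mu$ as $t\to\infty$, weakly as measures on $H^1(\T^3)$ with its norm topology.

\noindent\textup{(iii)} For every $u_0\in H^1(\T^3)$, the empirical measures $\frac1T\int_0^T\dl_{u(t)}dt$ almost surely converge to $\mu$ in the same sense.
\end{theorem}

No relation between the damping and the size of the noise is required.

The proof has three steps. Let $R$ bound the $H^1$-norm of the solution on a unit time interval. The first step is an $\eps$-regularity statement (Proposition \ref{Prop:reg}): the solution can concentrate at frequency $N$ only if an incoming linear wave focuses within $R^C$ dyadic scales of $N$. This bounds the critical norm $L^4_tL^\infty_x$ by $\exp(R^C)$. That bound is not enough. Inserted in Gronwall's inequality, it still allows frequencies of size $\exp(\exp(R^C))$ to appear in unit time.

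The second step removes one exponential (Proposition \ref{Prop:speed}). We show that the highest frequency at which the solution can concentrate increases by a factor of at most $\exp(R^C)$ in unit time. The difficulty is that, on $\T^3$, the wave emitted by one concentration partially refocuses at rational times and may trigger another. We prove that the number of such events decreases geometrically as one moves up in frequency.

The third step is probabilistic. Along a stationary solution, the logarithm of this highest frequency is a stationary sequence whose upward increments are integrable. It is therefore $o(t)$, although we never show that it is integrable itself. We can then couple two solutions by controlling the frequencies below $e^{\kappa t}$ for a small $\kappa>0$. This has a finite cost, and no moment bound on the amplification is needed.

Several ingredients come from earlier work. The interaction Morawetz identity is from \cite{CKSTT04,CKSTT08}; it is applied after subtracting a linear wave in, for example, \cite{SSW21}. The treatment of the distant past in Duhamel's formula goes back to \cite{BO99}, and Lemma \ref{Lem:past} is a nonlinear relative of the extinction lemma of \cite{IP12}. The control of the nonlinearity in $L^2_tL^1_x$ by the Morawetz norm appears in \cite{KV12,CH26}. The iteration over scales is modeled on \cite{CKN82}. The smallness of the conjugate part of the linearization is used in \cite{CXZZ25,LLS26}. The coupling is an asymptotic coupling in the sense of \cite{Ha02,GMR17,KS18}, with a feedback like that of \cite{NP26}. The lemma on stationary sequences is classical in random dynamical systems \cite{Ar98}.

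\begin{remark}\rm
We obtain no rate of convergence, and we use that all modes are forced. Both restrictions come from the third step.
\end{remark}

Section \ref{SEC:pre} contains the linear estimates. Section \ref{SEC:det} is deterministic and contains the first two steps. Theorem \ref{Th} is proved in Section \ref{SEC:Th}.

\section{Preliminary results and function spaces}\label{SEC:pre}

Constants may depend on $\g$, $s$ and $\phi$. We write $\|\cdot\|_p$ for the norm of $L^p(\T^3)$ and $\LL=i\dt+\Delta+i\g$. The letters $K,M,N,Q$ denote dyadic numbers $\ge1$. As in \cite{IP12}, the symbol of $P_{\le N}$ is a product of three smooth one-dimensional cutoffs; it equals $1$ for $|n|_\infty\le N$ and vanishes for $|n|_\infty\ge2N$. We set $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=\mathrm{Id}-P_{\le N}$.

\subsection{Function spaces}
We measure concentration at frequency $N$ by
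\[
b_N[v](t):=N^{-\frac12}\|P_Nv(t)\|_\infty\les\|P_Nv(t)\|_{H^1}.
\]
A \emph{box of level $N$} is an interval $[jN^{-2},(j+1)N^{-2}]$ with $j\in\Z$. For an interval $J$, put
\begin{gather*}
\|v\|_{A(J)}^3:=\sum_N\ \sum_{I\text{ box of level }N}\ \sup_{t\in I\cap J}b_N[v](t)^3,\qquad
\|v\|_{X(J)}:=\|v\|_{L^\infty(J;H^1)}+\|\LL v\|_{L^1(J;H^1)},\\
Y(J):=C(J;H^1)\cap L^4(J;L^\infty),\qquad Z(J):=C(J;H^s\cap W^{1,\infty})\cap C^{1/3}(J;L^2).
\end{gather*}
The ability of $g\in H^1$ to focus at frequencies above $K$ is measured by the seminorm
\begin{equation}\label{Phi}
\Phi_K(g):=\sup_{N\ge K}\ \sup_{t\in\R}\ N^{-\frac12}\|S(t)P_Ng\|_\infty\les\sup_{N\ge K}\|P_Ng\|_{H^1}.
\end{equation}
It decreases to $0$ as $K\to\infty$.

\subsection{Linear and Strichartz estimates}
Let $\FF_Q$ be the set of numbers $\theta=2\pi a/q$ with $1\le q\le Q$ and $\gcd(a,q)=1$, and write $q(\theta)=q$. Let $k_N(t)$ be the norm of $S(t)P_{\le N}:L^1\to L^\infty$. We use the following bound of Bourgain \cite[Lemma 3.18]{BO93}, in the form given in \cite[Section 4]{IP12}.

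\begin{lemma}\label{Lem:ker}
If $\theta\in\FF_N$ and $|t-\theta|\le\frac{2\pi}{q(\theta)N}$, then
$k_N(t)\les N^3q(\theta)^{-\frac32}\jb{N^2(t-\theta)}^{-\frac32}$.
\end{lemma}

By Dirichlet's lemma, every $t$ admits such a $\theta$. The case $\theta=0$ gives
\begin{equation}\label{disp}
k_N(t)\les\min(N^3,|t|^{-\frac32}),\qquad|t|\le2\pi/N.
\end{equation}
An interval $I$ meets $O(1+q_0^2|I|)$ of the arcs with $q(\theta)\sim q_0$, and each of them contributes $O(Nq_0^{-3/2})$ to the integral of $k_N$. Summing over dyadic $q_0\le N$, we get
\begin{equation}\label{equi}
\int_Ik_N(t)dt\les N+N^{\frac32}|I|.
\end{equation}

Mixed-norm consequences of Lemma \ref{Lem:ker} are known; see for instance \cite{GOW14}. We prove the ones we need.

\begin{lemma}\label{Lem:Str}
Let $|J|\le2$ and $t_0\in J$. Then $\|S(t)g\|_{A(J)}\les\|g\|_{H^1}$ and
\[
\|v\|_{A(J)}+\|v\|_{L^4(J;L^\infty)}+\|v\|_{X(J)}\les\|v(t_0)\|_{H^1}+\|\LL v\|_{L^1(J;H^1)}.
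\]
Moreover,
\begin{equation}\label{refined}
\|P_{>K}v\|_{L^3(J;L^\infty)}\les K^{-\frac16}\|v\|_{A(J)},\qquad
\|P_{>K}v\|_{L^4(J;L^\infty)}^4\les\|v\|_{A(J)}^3\sup_{N>K,\,t\in J}b_N[v](t).
\end{equation}
\end{lemma}

\begin{proof}
Fix $N$. Choose a time $t_j\in J$ in the $j$-th box of level $N$ and a point $x_j\in\T^3$, and let $Tg=(S(t_j)P_{\le2N}g(x_j))_j$. The entries of $TT^*$ are $O(N^3h_{j-j'})$, where
\[
h_j=N^{-3}\sup\{k_{2N}(t):|t-jN^{-2}|\le N^{-2}\}.
\]
By Lemma \ref{Lem:ker}, $h_j\les q(\theta)^{-3/2}\jb{j-N^2\theta}^{-3/2}$ for some $\theta$ with $|\theta|\les1$. Hence $\sum_jh_j^{3/2}\les\sum_qq\cdot q^{-9/4}\les1$. Young's inequality gives $\|TT^*\|_{\ell^{3/2}\to\ell^3}\les N^3$, so $\|TP_Ng\|_{\ell^3}\les N^{3/2}\|P_Ng\|_2$. Summing in $N$ proves the first bound. Duhamel's formula and Minkowski's inequality then give the bounds in $A(J)$ and $X(J)$.

Let $a_N^3$ be the contribution of level $N$ to $\|v\|_{A(J)}^3$. Then $\|P_Nv\|_{L^3L^\infty}\le N^{-1/6}a_N$, which gives the first part of \eqref{refined}. For the second, expand $(\sum_{N>K}\|P_Nv\|_\infty)^4$ and put the factor of lowest frequency in $L^\infty_t$. This leaves the supremum in \eqref{refined} times
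\[
\sum_{N_2\le N_3\le N_4}N_2^{\frac13}(N_3N_4)^{-\frac16}a_{N_2}a_{N_3}a_{N_4}\les\sum_Na_N^3 .
\]
The bound in $L^4L^\infty$ follows.
\end{proof}

The next lemma deals with potentials of low frequency.

\begin{lemma}\label{Lem:osc}
Let $|J|\le1$, $N\ge8M$, and $V(t,x)=\sum_{|k|_\infty\le M}\widehat V_k(t)e^{ik\cdot x}$ with $\|\widehat V_k\|_{C^{1/3}(J)}\le1$. Then
\[
\Big\|\int_JS(-t)P_{>N}(V\cj v)dt\Big\|_{H^1}\les M^3N^{-\frac16}\|v\|_{X(J)}.
\]
If $\widehat V_0=0$, then also, for all $T\in\R$,
\[
N^{-\frac12}\Big\|\int_JS(T-t)P_N(Vv)dt\Big\|_\infty\les M^3N^{-\frac16}\|v\|_{X(J)}.
\]
\end{lemma}

\begin{proof}
Fix $k$, and let $v_n(t)$ be the Fourier coefficients of $S(-t)v(t)$. This function has total variation $O(\|v\|_{X(J)})$ in $H^1$. We must estimate $\int_J\widehat V_ke^{it\Omega}\cj{v_n}dt$ with $\Omega=|k-n|^2+|n|^2$ in the first case, and $\int_J\widehat V_ke^{it\Omega}v_ndt$ with $\Omega=2n\cdot k+|k|^2$ in the second. By H\"older continuity, the integral of $\widehat V_ke^{it\Omega}$ over any subinterval is $O(|\Omega|^{-1/3})$. After an integration by parts, the modes with $|\Omega|\ge N^{1/2}$ thus contribute $O(N^{-1/6}\|v\|_{X(J)})$ in $H^1$. Other modes occur only in the second case. As $k\ne0$, there are $O(N^{5/2})$ of them, and by Cauchy-Schwarz they contribute $O(N^{5/4}N^{-1}\|v\|_{X(J)})$ in $L^\infty$. Now sum over $k$.
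\end{proof}

\subsection{Regularity of the stochastic convolution}

\begin{lemma}\label{Lem:sconv}
For every $T>0$, $\Psi\in Z([0,T])$ almost surely, and $\|\Psi\|_{Z([0,T])}$ has moments of all orders.
\end{lemma}

\begin{proof}
Continuity in $H^s$ is standard; see \cite[Lemma 3.4]{CM19}. Let $\eps=\frac{s-1}2$. For each $x$, the Gaussian variable $\jb\nb^{1+\eps}(\Psi(t)-\Psi(t'))(x)$ has variance
\[
\les\sum_n\jb n^{2+2\eps}|\phi_n|^2\min(1,\jb n^2|t-t'|)\les|t-t'|^\eps .
\]
Kolmogorov's criterion gives continuity in $W^{1+\eps,r}\subset W^{1,\infty}$ for large $r$. In the same way, $\E\|\Psi(t)-\Psi(t')\|_2^2\les|t-t'|$ gives the H\"older bound. The moments are finite by Fernique's theorem.
\end{proof}

\section{Energy-critical NLS with a perturbation}\label{SEC:det}

Writing $u=v+\Psi$ leads to the equation
\begin{equation}\label{PNLS}
\LL v=\NN(v+f),
\end{equation}
which we study in this section for a deterministic function $f$.

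\subsection{Local well-posedness}
If $u,u'$ have norms at most $\alpha$ in $L^4L^\infty$ and at most $\alpha'$ in $L^\infty H^1$, then
\begin{equation}\label{nonlin}
\|\NN(u)-\NN(u')\|_{L^1H^1}\les\alpha^4\|u-u'\|_{L^\infty H^1}+\alpha^3\alpha'\|u-u'\|_{L^4L^\infty}.
\end{equation}
Together with Lemma \ref{Lem:Str}, the usual contraction argument on intervals where the $L^4L^\infty$-norm is small gives the following.

\begin{lemma}\label{Lem:loc}
\textup{(i)} For $v(0)\in H^1$ and $f\in Y([0,T])$, \eqref{PNLS} has a unique maximal solution that is locally in $Y$. It extends as long as its $L^4L^\infty$-norm stays finite.

\noindent\textup{(ii)} Let $v\in Y([0,T])$ be a solution. A perturbation of $(v(0),f)$ of size $\eps\le\eps_1$ in $H^1\times Y([0,T])$ changes $v$ by at most $C\eps$ in $Y([0,T])$. Here $\eps_1$ and $C$ depend only on $T$ and on a bound for $\|v+f\|_{Y([0,T])}$.

\noindent\textup{(iii)} Let $u\in Y([0,T])$ and let $N(t)$ be piecewise constant. Then \textup{(i)} holds for
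\begin{equation}\label{diff}
\LL w=P_{>N(t)}\big(\NN(u+w)-\NN(u)\big),
\end{equation}
and $\|w\|_{Y([0,T])}\le C\|w(0)\|_{H^1}$ if $\|w(0)\|_{H^1}\le\eps_1$. Here $\eps_1$ and $C$ depend only on $T$ and on a bound for $\|u\|_{Y([0,T])}$.
\end{lemma}

For the rest of the section we assume that $J=[t_1,t_2]$, $|J|\le1$, $R\ge2$, and
\begin{equation}\label{H}
v\in Y(J)\text{ solves \eqref{PNLS} on }J,\qquad\|v\|_{L^\infty(J;H^1)}+\|f\|_{Z(J)}\le R.
\end{equation}
We extend $v$ to $t<t_1$ as a solution of $\LL v=0$, and we extend $f$ by zero. With $u=v+f$, we then have $\LL v=\ind_J\NN(u)$ and $\|v(t)\|_{H^1}\les R$ on $[t_1-1,t_2]$. We abbreviate $b_N=b_N[v]$.

We write $a\lea b$ for $a\le R^Cb$. We fix a dyadic number $\Ld\in[R^{C_*},2R^{C_*})$ and put $L=\Ld^5$. The constant $C_*$ is large. The exponents $C$ in $\lea$ and in $R^C$ do not depend on it, except in the final bound of Proposition \ref{Prop:st}. Thus any such factor $R^C$ is smaller than $\Ld^{1/100}$.

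We record some elementary bounds. Since $\|P_Mf\|_\infty\les RM^{-1}$, we have $b_M[u]\le b_M+CRM^{-3/2}$. By interpolation between $L^2$ and $L^\infty$,
\begin{equation}\label{L8}
\|P_Mu\|_8^4\les RM^{\frac12}b_M[u]^3 .
\end{equation}
Hence $U_M:=\sum_{M'\le M}\|P_{M'}u\|_8\lea M^{1/8}$. In the telescoping sum $\sum_M(\NN(P_{\le M}u)-\NN(P_{\le M/2}u))$, only the terms with $M\ge N/32$ have frequency $N$. So, for $N\ge64$,
\begin{equation}\label{source}
\|P_N\NN(u)\|_1\les R\sum_{M\ge N/32}M^{-1}U_M^4\lea N^{-\frac12}.
\end{equation}
The derivative of $\NN$ at $P_{\le M}u$ is the map $w\mapsto V_1w+V_2\cj w$, where
\begin{equation}\label{V}
V_1=3|P_{\le M}u|^4,\qquad V_2=2|P_{\le M}u|^2(P_{\le M}u)^2.
\end{equation}
These potentials have frequencies $|n|_\infty\le8M$. Since $\|\dt v\|_{H^{-1}}\lea1$, Bernstein's inequality gives
\begin{equation}\label{Vbd}
\|V_i\|_{L^\infty(J;L^\infty)}\lea M^2,\qquad\|V_i\|_{C^{1/3}(J;L^\infty)}+\|\nb V_i\|_{L^\infty(J;L^\infty)}\lea M^4.
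\end{equation}

\subsection{Interaction Morawetz estimate and $\eps$-regularity}
We do not project the equation to high frequencies. We subtract a linear wave instead.

\begin{lemma}\label{Lem:Mor}
Let $0<\ld\le1$ and let $I\subset[t_1-1,t_2]$ be an interval with $|I|\le\ld$. Let $\LL z=0$ and $\|z\|_{L^\infty(I;H^1)}\les R$. Put $w=v-z$ and $\zeta=z+f$. Assume that
\[
\inf_{t\in I}\|w(t)\|_2\les R\ld,\qquad
\ld^{-\frac12}\|\zeta\|_{L^2(I;L^\infty)}+\ld^{\frac12}\|\nb\zeta\|_{L^2(I;L^\infty)}\le\Ld^{-\frac12}.
\]
Then $\|w\|_{L^\infty(I;L^2)}\lea\ld$ and $\|w\|_{L^4(I\times\T^3)}^4\lea\ld^3$.
\end{lemma}

\begin{proof}
Let $m=\|w\|_{L^\infty L^2}$, $\KK=\|w\|_{L^4_{t,x}}^4$, $\alpha=\|\zeta\|_{L^2L^\infty}$ and $\alpha'=\|\nb\zeta\|_{L^2L^\infty}$. All four are finite. We have $\LL w=G:=\ind_J\NN(w+\zeta)$. The densities $\rho=|w|^2$ and $p=2\Im(\cj w\nb w)$ satisfy
\begin{align*}
\dt\rho&=-\Div p-2\g\rho+2\Im(\cj wG),\\
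\dt p_j&=\partial_j\Delta\rho-4\partial_k\Re(\partial_j\cj w\,\partial_kw)-2\g p_j+2\Re(G\partial_j\cj w-w\partial_j\cj G).
\end{align*}
H\"older's and Sobolev's inequalities give
\begin{equation}\label{Hol}
\|w\|_5^5\lea\|w\|_4^2,\qquad\|\zeta^5\|_2\lea\|\zeta\|_\infty^2,\qquad\|w^2\zeta^2\|_1\le\|w\|_3^2\|\zeta\|_6^2\lea m.
\end{equation}
Since $\Im(\cj w\NN(w))=0$, we have $|\Im(\cj wG)|\les|w||\zeta|^5+|w|^5|\zeta|$. Therefore
\begin{equation}\label{mass}
F:=\int_I\int|\Im(\cj wG)|\lea m\alpha^2+\alpha\KK^{\frac12},\qquad m^2\lea\ld^2+F.
\end{equation}

Let $\omega$ be an even function on $\T^3$ that equals $|x|$ near $0$ and is smooth elsewhere. Then $|\nb\omega|\les1$, $\nb^2\omega\ge-C\,\mathrm{Id}$, $|\Delta\omega|\les|x|^{-1}$ and $-\Delta^2\omega=8\pi\dl_0+O(1)$. The computation below is justified by first mollifying $\omega$; note that $w(t)\in H^1\cap L^\infty$ for almost every $t\in I\cap J$. Put
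\[
\mathbf a=\nb\omega*\rho,\qquad\mathcal M(t)=\int\mathbf a\cdot p\,dx .
\]
We have $|\mathbf a|\les m^2$, $|\mathcal M|\lea m^3$ and $\Div\mathbf a\ge-Cm^2$. Hardy's inequality gives $|\Div\mathbf a|\lea m$.

The terms of $\mathcal M'$ that do not involve $G$ or $\g$ are
\[
\iint(-\Delta^2\omega)(x-y)\rho(x)\rho(y)+\iint\partial_j\partial_k\omega(x-y)\Big(4\rho(y)\Re(\partial_j\cj w\,\partial_kw)(x)-p_j(y)p_k(x)\Big).
\]
After symmetrization in $x,y$, the matrix in parentheses is nonnegative by Cauchy-Schwarz. So these terms are at least $8\pi\|w\|_4^4-R^Cm^2$. The damping contributes $-4\g\mathcal M$. The term $\Im(\cj wG)$ contributes $O(R^CmF)$ after integration in time. The remaining term is
\[
2\Re\int G\,(2\mathbf a\cdot\nb\cj w+\cj w\Div\mathbf a)\,dx .
\]
Let $t\in J$. The part $\NN(\zeta)$ of $G$ contributes $O(R^Cm^2\|\zeta\|_\infty^2)$, by \eqref{Hol}. For the part $\NN(w+\zeta)-\NN(\zeta)$, write
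\[
H(w,\zeta)=\tfrac16|w+\zeta|^6-\tfrac16|\zeta|^6-\Re(\NN(\zeta)\cj w)=\sum_{j=2}^6H_j,
\]
where $H_j$ has degree $j$ in $(w,\cj w)$. The $w$-derivative of $H$ in a direction $h$ is $\Re((\NN(w+\zeta)-\NN(\zeta))\cj h)$. By the chain rule and an integration by parts, this part contributes twice
\[
\int\Div\mathbf a\sum_{j=2}^6(j-2)H_j\,dx-2\int\partial_\zeta H\,[\mathbf a\cdot\nb\zeta]\,dx .
\]
As $H_6=\frac16|w|^6$, Young's inequality gives $\sum(j-2)H_j\ge-C|w|^2|\zeta|^4$. Also $|\partial_\zeta H|\les|w|^2|\zeta|^3+|w|^5$. We split $\Div\mathbf a=(\Div\mathbf a+Cm^2)-Cm^2$ and use \eqref{Hol}. The last display is then at least
\[
-R^Cm^2\Big(1+\|\zeta\|_\infty^2+\|\nb\zeta\|_\infty\big(m\|\zeta\|_\infty+\|w\|_4^2\big)\Big).
\]
Integration over $I$ yields
\begin{equation}\label{Mor}
\KK\lea m^3+\ld m^2+mF+m^2\alpha^2+m^2\alpha'(m\alpha+\KK^{\frac12}).
\end{equation}

Put $\widetilde m=m/\ld$ and $\widetilde\KK=\KK/\ld^3$. From \eqref{mass} we get $\widetilde m^2\lea1+\Ld^{-1/2}\widetilde\KK^{1/2}$. Then \eqref{Mor} gives
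\[
\widetilde\KK\lea1+\widetilde m^3+\Ld^{-\frac12}(1+\widetilde m^2)\widetilde\KK^{\frac12}\lea1+\widetilde\KK^{\frac34}+\Ld^{-1}\widetilde\KK .
\]
Hence $\widetilde\KK\lea1$ and $\widetilde m\lea1$.
\end{proof}

For $M\ge\Ld^{10}$ and $t\in[t_1-\frac12,t_2]$, we define the amplitude of the \emph{incoming wave} by
\[
g_M(t):=M^{-\frac12}\big\|S_\g(\Ld^{10}M^{-2})P_Mv(t-\Ld^{10}M^{-2})\big\|_\infty .
\]

\begin{proposition}\label{Prop:reg}
Let $t_0\in J$ and $N\ge4^L$. Suppose that $g_M(t)\le\Ld^{-2}$ whenever $2^{-L}N\le M\le2^LN$ and $t_0-4^LN^{-2}\le t\le t_0$. Then $b_N(t_0)\le\Ld^{-1/5}$.
\end{proposition}

\begin{proof}
Let $I_r=[t_0-r^2,t_0]$. We call a dyadic scale $r\le2^{-L}$ \emph{good} if there are an interval $I$ with $I_r\subset I\subset I_{2r}$ and a time $t_*\in I$ such that
\begin{equation}\label{good}
z(t):=S_\g(t-t_*)P_{\le\Ld/r}v(t_*)\qquad\text{satisfies}\qquad\|z\|_{L^2(I;L^\infty)}\le\Ld^{-\frac54}r^{\frac12}.
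\end{equation}

\smallskip\noindent{\bf Step 1: consequences of goodness.}
Let $r$ be good. We have $\|v(t_*)-z(t_*)\|_2\les Rr/\Ld$ and $\|\nb z\|_\infty\les(\Ld/r)\|z\|_\infty$. Thus Lemma \ref{Lem:Mor} applies with $\ld=r/\Ld$; the contribution of $f$ is negligible as $r\le2^{-L}$. Since $\|\dt z\|_\infty\les(\Ld/r)^2\|z\|_\infty$, the function $\|z(t)\|_\infty$ is essentially constant on intervals of length $(r/\Ld)^2$. So \eqref{good} gives $\|z\|_{L^\infty(I;L^\infty)}\les\Ld^{-1/4}r^{-1/2}$ and $\int_I\|\zeta\|_\infty^4\les\Ld^{-3}$. We also have
\[
\|\NN(w+\zeta)-\NN(\zeta)\|_1\les\|\zeta\|_8^4\|w\|_2+\|w\|_5^5\lea\|\zeta\|_\infty\|w\|_2+\|w\|_4^2 .
\]
Hence, on $I_r$,
\begin{equation}\label{split}
\ind_J\NN(u)=F_r+G_r,\qquad\|F_r\|_{L^1(I_r;H^1)}\lea\Ld^{-3},\qquad\|G_r\|_{L^2(I_r;L^1)}\lea(r/\Ld)^{\frac32},
\end{equation}
with $F_r=\ind_J\NN(\zeta)$. By Bernstein's inequality, $b_{1/r}(t_0)\lea\Ld^{-1/4}+\Ld^{-1}$. It is therefore enough to show that $1/N$ is good.

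\smallskip\noindent{\bf Step 2: the first good scales.}
We have $\|P_Mv(t_0)\|_{H^1}>\Ld^{-2}$ for only $O(R^2\Ld^4)$ values of $M$. As $L=\Ld^5$, some range $[M_1,\Ld^7M_1]\subset[2^{-L}N,N]$ contains none of them. Let $\Ld^3M_1\le1/r\le\Ld^6M_1$ and take $t_*=t_0$, $I=I_r$. Then
\[
\|z(t)\|_\infty\les RM_1^{\frac12}+\Ld^{-2}(\Ld/r)^{\frac12}\les R\Ld^{-\frac32}r^{-\frac12},
\]
so $r$ is good.

\smallskip\noindent{\bf Step 3: induction.}
Let $\Ld^6M_1<1/r\le N$, and assume that all scales in $[2r,\Ld^3r]$ are good. Take $t_*\in[t_0-2r^2,t_0-r^2]$, $I=[t_*,t_0]$ and $t_-=t_0-\Ld^6r^2$. For $t\in I$,
\[
z(t)=S_\g(t-t_-)P_{\le\Ld/r}v(t_-)-i\int_{t_-}^{t_*}S_\g(t-t')P_{\le\Ld/r}\ind_J\NN(u)(t')dt'.
\]
All time differences below are short enough for \eqref{disp} to apply, because $M_1\ge2^L$.

Consider the first term. Its frequencies $M\le\Ld^{-3}/r$ contribute $O(R\Ld^{-3/2}r^{-1/2})$ in $L^\infty$. For $\Ld^{-3}/r<M\le\Ld/r$, we use Duhamel's formula on $[t-\Ld^{10}M^{-2},t_-]$. By \eqref{disp} and \eqref{source},
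\[
\|S_\g(t-t_-)P_Mv(t_-)\|_\infty\le M^{\frac12}g_M(t)+R^C(\Ld^3r)^{-1}M^{-\frac12}.
\]
Summing in $M$, we find that the first term is $O(R^C\Ld^{-3/2}r^{-1/2})$ in $L^\infty$.

We split the integral into the pieces $I_{r'}\setminus I_{r'/2}$, with $4r\le r'\le\Ld^3r$ dyadic, and the last piece $[t_0-4r^2,t_*]\subset I_{2r}$. On each piece we use \eqref{split} at the corresponding scale. By Bernstein's inequality, each $F_{r'}$ contributes $O(R^C(\Ld/r)^{1/2}\Ld^{-3})$ in $L^\infty$, and there are $O(\log\Ld)$ of them. If $r'\ge4r$, then $t-t'\ge r'^2/8$ on the piece. So $G_{r'}$ contributes
\[
\lea r'^{-3}\cdot r'\cdot(r'/\Ld)^{\frac32}=\Ld^{-\frac32}r'^{-\frac12}
\]
in $L^\infty$, which is summable in $r'$. By Minkowski's inequality, the contribution of $G_{2r}$ to $\|z\|_{L^2(I;L^\infty)}$ is
\[
\les\int_{t_0-4r^2}^{t_*}\min\big((\Ld/r)^2,(t_*-t')^{-1}\big)\|G_{2r}(t')\|_1dt'.
\]
The average of this over $t_*\in[t_0-2r^2,t_0-r^2]$ is $\lea r^{-2}(\log\Ld)\,r\,(r/\Ld)^{3/2}$. For a suitable $t_*$ we conclude that
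\[
\|z\|_{L^2(I;L^\infty)}\le R^C(\log\Ld)\Ld^{-\frac32}r^{\frac12}\le\Ld^{-\frac54}r^{\frac12}.
\]
Thus $r$ is good, and the induction reaches $r=1/N$.
\end{proof}

\subsection{Refocusing at rational times}
We now estimate the incoming wave. Put $C_1=50+\frac3{s-1}$ and
\[
b_N^\lin(t):=N^{-\frac12}\|S(t-t_1)P_Nv(t_1)\|_\infty .
\]

\begin{lemma}\label{Lem:past}
Let $B\ge R+\|v\|_{X(J)}$, $Q\ge2$, $N\ge Q^{C_1}$, $t\in J$ and $T\in\R$. For $\theta\in\FF_Q$, let $d_\theta=\dist(T-\theta,[t_1,t])$ and
\[
\beta_\theta=\sup\big\{b_M(t'):M\ge N/Q^2,\ t'\in[t_1,t],\ |T-t'-\theta|\le QN^{-2}\big\},
\]
with $\sup\emptyset=0$. Then
\[
N^{-\frac12}\|S(T-t)P_Nv(t)\|_\infty\le e^{-\g(t-t_1)}b_N^\lin(T)+R^C\sum_{\theta\in\FF_Q}\frac{\beta_\theta^3}{q(\theta)^{\frac32}\jb{N^2d_\theta}^{\frac12}}+B^CQ^{-\frac1{11}}.
\]
\end{lemma}

\begin{proof}
Define $V_1,V_2$ by \eqref{V} with $M=Q$, and write
\[
\NN(u)=\NN(P_{\le Q}u)+V_1P_{>Q}u+V_2\cj{P_{>Q}u}+\mathcal R .
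\]
Let $V_0(t)$ be the spatial mean of $V_1$. It is real and $V_0\lea1$. Put $\vartheta(t)=\int_{t_1}^t(\g+iV_0)$. Since $P_N$ annihilates the terms that contain only $P_{\le Q}u$,
\[
i\dt\big(e^\vartheta S(-t)P_Nv\big)=e^\vartheta S(-t)P_N\big[(V_1-V_0)v+V_2\cj v+V_1f+V_2\cj f+\mathcal R\big].
\]
We integrate over $[t_1,t]$, apply $N^{-1/2}S(T)$ and take the $L^\infty$-norm. By Lemma \ref{Lem:osc} and \eqref{Vbd}, the first two terms contribute $O(B^CQ^7N^{-1/6})$. The next two contribute $O(R^CQ^2N^{1-s})$. Both bounds are $O(B^CQ^{-1})$.

The term $\mathcal R$ is at least quadratic in $P_{>Q}u$. Telescoping as in \eqref{source} gives
\begin{equation}\label{rest}
\|P_N\mathcal R\|_1\les R\sum_{M\ge N/32}M^{-1}U_M'U_M^3,\qquad U_M':=\sum_{Q<M'\le M}\|P_{M'}u\|_8 .
\end{equation}
It remains to bound $N^{-1/2}\int_{t_1}^tk_{2N}(T-t')\|P_N\mathcal R(t')\|_1dt'$.

On the arc $|T-t'-\theta|\le QN^{-2}$ with $\theta\in\FF_Q$, \eqref{L8} gives $U_M^4\lea M^{1/2}\beta_\theta^3+M^{1/2}Q^{-1}$ for $M\ge N/32$. Hence $N^{1/2}\|P_N\mathcal R\|_1\lea\beta_\theta^3+Q^{-1}$ there. By Lemma \ref{Lem:ker}, this arc contributes
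\[
\lea q(\theta)^{-\frac32}\jb{N^2d_\theta}^{-\frac12}(\beta_\theta^3+Q^{-1}).
\]
For each $q$ there are $O(q)$ such arcs that meet $[t_1,t]$. So the terms $Q^{-1}$ add up to $O(R^CQ^{-1/2})$.

Let $\nu$ be the measure $N^{-3/2}k_{2N}(T-t')dt'$ on the rest of $[t_1,t]$. On this set $k_{2N}\les N^3Q^{-3/2}$. Together with \eqref{equi}, this shows that a box of level $M$ has measure
\[
\les\min\big(M^{-2}+N^{-\frac12},\,Q^{-\frac32}N^{\frac32}M^{-2}\big).
\]
We have $\|u\|_{A(J)}\les B$ by Lemma \ref{Lem:Str}. So \eqref{L8} gives
\[
\int\|P_Mu\|_8^4\,d\nu\le B^C\Big(M^{-\frac32}+\min\big((M/N)^{\frac12},Q^{-\frac32}(N/M)^{\frac32}\big)\Big).
\]
The minimum is at most $Q^{-3/8}$ and decays geometrically on both sides of its peak. Summing fourth roots, we obtain $\|U_M\|_{L^4(\nu)}\le B^C$ and $\|U_M'\|_{L^4(\nu)}\le B^CQ^{-3/32}$, uniformly in $M$. By \eqref{rest} and H\"older's inequality, the rest of $[t_1,t]$ contributes at most $B^CQ^{-3/32}$.
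\end{proof}

Let $N\ge\max(Q^{C_1},\Ld^{10})$ and $T\in[t_1-\frac12,t_2]$. We apply the lemma with $t=T-\Ld^{10}N^{-2}$, so that $N^2d_0=\Ld^{10}$, and obtain
\begin{equation}\label{gbd}
g_N(T)\le Cb_N^\lin(T)+R^C\Big(\Ld^{-5}+\sum_{\theta\ne0}q(\theta)^{-\frac32}\beta_\theta^3\Big)+B^CQ^{-\frac1{11}}.
\end{equation}
If $t<t_1$, this holds trivially with only the first term on the right.

\subsection{A space-time bound}

\begin{proposition}\label{Prop:st}
Under \eqref{H}, we have $\|v\|_{L^4(J;L^\infty)}+\|v\|_{X(J)}\le\exp(R^C)$.
\end{proposition}

\begin{proof}
Write $\Sigma(J)=\int_J\|v\|_\infty^4dt$. By \eqref{nonlin}, $\|v\|_{X(J)}\lea1+\Sigma(J)$. We claim that, for a suitable constant $C_2$,
\[
|J|\le2^{-C_2L}\quad\text{and}\quad\Sigma(J)\le2\cdot2^{3L}\qquad\Longrightarrow\qquad\Sigma(J)\le2^{3L}.
\]
The proposition follows from this by a continuity argument and a subdivision of $J$.

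Under these hypotheses we may take $B=2^{4L}$. Choose $Q=2^{CL}$ so that the last term in \eqref{gbd} is at most $\Ld^{-5}$. Put $N_1=4^LQ^{C_1}$, and choose $C_2$ so that $N_1^2|J|\le\Ld^{-1}$. A nonzero $\theta\in\FF_Q$ has $|\theta|\ge2\pi/Q$, so the sum in \eqref{gbd} vanishes. Hence, for $M\ge Q^{C_1}$, the inequality $g_M(t)>\Ld^{-2}$ forces $b_M^\lin(t)\gtrsim\Ld^{-2}$. By Lemma \ref{Lem:Str}, this happens in only $O(R^3\Ld^6)$ boxes, counted over all levels.

Call a box $I$ of level $N\ge N_1$ \emph{active} if $b_N>\Ld^{-1/5}$ somewhere in $I\cap J$. By Proposition \ref{Prop:reg}, an active box lies within $L$ dyadic levels, and within distance $4^LN^{-2}$, of one of the boxes just found. So there are $O(R^3\Ld^6L4^L)$ active boxes. Divide each of them into $\Ld$ equal parts. The division points cut $J$ into at most $2^{3L}$ intervals $J'$.

For each $J'$ and each $N$, either $N^2|J'|\le\Ld^{-1}$ or $b_N\le\Ld^{-1/5}$ on $J'$. We use Bernstein's inequality for the first kind of frequencies and \eqref{refined} for the second. For every interval $J''\subset J'$, this gives
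\[
\Sigma(J'')\les R^4\Ld^{-1}+\Ld^{-\frac15}\|v\|_{X(J'')}^3\lea\Ld^{-\frac15}(1+\Sigma(J''))^3 .
\]
By continuity, $\Sigma(J')\le1$. This proves the claim.
\end{proof}

From now on, $B$ denotes a number of the form $\exp(R^C)$ with $B\ge R+2^L+\|v\|_{X(J)}+\|u\|_{Y(J)}$.

\subsection{The speed of the cascade}
The next proposition is the main estimate of the paper.

\begin{proposition}\label{Prop:speed}
The following holds for every sufficiently large constant $C_0$. Assume \eqref{H}, and let
\[
0<\dl\le\exp(-R^{C_0}),\qquad\Phi_K(v(t_1))\le\dl,\qquad M\ge K\exp\big((\log\tfrac1\dl)^3\big).
\]
Then $\Phi_M(v(t))\le e^{-\g(t-t_1)}\dl+\dl^{3/2}$ for all $t\in J$.
\end{proposition}

\begin{proof}
Since $C_0$ is large, each of the powers $B^C$ that occur is at most $\dl^{-1/100}$. Fix $Q\sim\dl^{-30}$, so that $B^CQ^{-1/11}\le\dl^2$. In Steps 1--3 we assume that $|J|\le\tau:=\Ld^{-30}$ and $K\ge Q^{C_1}$.

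\smallskip\noindent{\bf Step 1: a recursion.}
For $m\in\Z$, let $\WW_m=[mQ^{-3},(m+1)Q^{-3})$. Define
\begin{align*}
\beta_m(K)&=\sup\{b_N(t):N\ge K,\ t\in\WW_m\cap J\},\qquad x_m(K)=\beta_m(K)\ind_{\{\beta_m(K)>\dl\}},\\
\beta^\lin_m(K)&=\sup\{b^\lin_N(t):N\ge K,\ t\in\WW_m\cap[t_1-1,t_2]\}.
\end{align*}
These are nonincreasing in $K$. A box of level $N\ge K$ meets at most two of the $\WW_m$. So Lemma \ref{Lem:Str} gives
\begin{equation}\label{l3}
\|\beta(K)\|_{\ell^3}\les B,\qquad\|\beta^\lin(K)\|_{\ell^3}+\|\beta(K)\|_{\ell^\infty}\les R .
\end{equation}

Let $N\ge KQ^2$. In Lemma \ref{Lem:past}, each $\beta_\theta$ is at most the maximum of $O(1)$ of the $\beta_m(K)$. Different $\theta$ involve different $m$, since points of $\FF_Q$ are $2\pi Q^{-2}$-separated. As $\sum_qq\cdot q^{-9/4}<\infty$, H\"older's inequality gives
\begin{equation}\label{l9}
\sum_\theta q(\theta)^{-\frac32}\beta_\theta^3\les\|\beta(K)\|_{\ell^9}^3\les B\|\beta(K)\|_{\ell^\infty}^2 .
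\end{equation}
For the same reason, the indices $m$ with $\beta_m(K)\le\dl$ contribute only $O(B\dl^2)$ to this sum.

Put $\Gamma_j=q(\theta)^{-3/2}$ if $|jQ^{-3}-\theta|\le2Q^{-3}$ for some $\theta\in\FF_Q$ with $0<|\theta|\le2\tau$, and $\Gamma_j=0$ otherwise. There are at most $\tau q$ such $\theta$ with denominator $q$. Hence
\begin{equation}\label{Gam}
\|\Gamma\|_{\ell^3}\le\|\Gamma\|_{\ell^{3/2}}\les\tau^{\frac23}=\Ld^{-20}.
\end{equation}
Define
\[
y(K)=\beta^\lin(K)+\Gamma*x(K)^3 .
\]
We use Lemma \ref{Lem:past} with $T=t$, and \eqref{gbd}. For $N\ge KQ^2$ and $t\in\WW_m\cap[t_1-\frac12,t_2]$, we get
\begin{align}
\beta_m(KQ^2)&\le R^C\big(y_m(K)+x_m(K)^3+x_{m-1}(K)^3\big)+\tfrac\dl2,\label{rec1}\\
g_N(t)&\le R^C\big(y_m(K)+\Ld^{-5}\big).\label{rec2}
\end{align}
The cubic terms in \eqref{rec1} come from $\theta=0$.

If $y_m(K)+y_{m-1}(K)\le\Ld^{-3}$, then \eqref{rec2} and Proposition \ref{Prop:reg} give $x_m(KQ^3)\le\Ld^{-1/5}$. Otherwise we use $x_m\les R$. In both cases, with the constant of \eqref{rec1},
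\[
R^Cx_m(KQ^3)^3\le\tfrac1{100}x_m(K)+\Ld^4\big(y_m(K)+y_{m-1}(K)\big).
\]
We insert this in \eqref{rec1} with $KQ^3$ in place of $K$. The term $\dl/2$ can be absorbed when $x_m(KQ^5)\ne0$. We obtain
\[
x_m(KQ^5)\le\tfrac1{50}(x_m+x_{m-1})(K)+\Ld^5(y_m+y_{m-1}+y_{m-2})(K).
\]
By Young's inequality, \eqref{l3} and \eqref{Gam},
\begin{align}
\|x(KQ^5)\|_{\ell^3}&\le\tfrac1{25}\|x(K)\|_{\ell^3}+C\Ld^5\big(R+\Ld^{-20}\|x(K)\|_{\ell^3}^3\big),\label{rec3}\\
\|x(KQ^5)\|_{\ell^\infty}&\le\tfrac1{25}\|x(K)\|_{\ell^\infty}+C\Ld^5\big(\Phi_K(v(t_1))+\Ld^{-20}\|x(K)\|_{\ell^\infty}^2\|x(K)\|_{\ell^3}\big).\label{rec4}
\end{align}

\smallskip\noindent{\bf Step 2: few concentrations reach high frequencies.}
Let $n(K)=\|x(K)\|_{\ell^3}^3$. If $n(K)\le2\Ld^{18}$, then \eqref{rec3} gives $n(KQ^5)\le\frac18\Ld^{18}$. No smallness of $v(t_1)$ was used in \eqref{rec3}, so we may restart the argument at any time. Since $x_m\les R$, we can divide $J$, at endpoints of the $\WW_m$, into at most $\Ld^{-18}n(K)+1$ intervals on each of which the corresponding quantity $n(K)$ is at most $2\Ld^{18}$. We apply \eqref{rec3} on each of them, with $v$ extended linearly from that interval, and add the results:
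\[
n(KQ^5)\le\tfrac18n(K)+\tfrac18\Ld^{18}.
\]
Initially $n(K)\les B^3$. Hence $n(K')\le\Ld^{18}$ for all $K'\ge KQ^{C\log B}$.

\smallskip\noindent{\bf Step 3: none reach still higher frequencies.}
Assume that $\Phi_K(v(t_1))\le2\dl$. For $K'$ as in Step 2, \eqref{rec4} gives
\[
\|x(K'Q^5)\|_{\ell^\infty}\le\tfrac12\|x(K')\|_{\ell^\infty}+C\Ld^5\dl .
\]
After $O(\log\frac1\dl)$ iterations we reach a frequency $K''$ with $\|\beta(K'')\|_{\ell^\infty}\les\Ld^5\dl$. We now apply Lemma \ref{Lem:past} with arbitrary $T\in\R$, and bound the sum by \eqref{l9}. This gives
\begin{equation}\label{onestep}
\Phi_{K''Q^2}(v(t))\le e^{-\g(t-t_1)}\Phi_K(v(t_1))+\dl^{\frac74}\quad(t\in J),\qquad K''Q^2\le K\exp\big(C(\log\tfrac1\dl)^2\big).
\end{equation}

\smallskip\noindent{\bf Step 4: iteration.}
In general, we replace $K$ by a dyadic number of size $KQ^{C_1}$ and apply \eqref{onestep} on $\Ld^{30}$ consecutive intervals. The errors add up to $\Ld^{30}\dl^{7/4}\le\dl^{3/2}$, so the hypothesis of Step 3 is preserved. The frequency increases by a factor of at most $\exp(C\Ld^{30}(\log\frac1\dl)^2)\le\exp((\log\frac1\dl)^3)$.
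\end{proof}

\subsection{A Foia\c s-Prodi estimate}

\begin{lemma}\label{Lem:FP}
Let $J=[0,1]$, and let $\dl,M$ be as in Proposition \ref{Prop:speed}. Let $N\ge N'\ge64M$, and let $w\in Y([0,t])$ solve \eqref{diff} with $N(t)\equiv N$, where $t\le1$. Put $e=\|w\|_{L^\infty([0,t];H^1)}$. There is a constant $C$, independent of $C_0$, such that if $B^Ce\le1$, then $\|w\|_{X([0,t])}\le B^Ce$ and
\[
e^{2\g t}\|w(t)\|_{H^1}^2\le\|w(0)\|_{H^1}^2+B^Ce^2\big(\dl^{\frac14}+e+M^7N'^{-\frac16}\big)+B^CM^2N'^{\frac12}\,e\,\|P_{\le N'}w\|_{L^\infty([0,t];H^1)}.
\]
\end{lemma}

\begin{proof}
Divide $[0,t]$ into at most $B^C$ intervals on which $\|u\|_{L^4L^\infty}\le R^{-C}$. On each of them, \eqref{nonlin}, Lemma \ref{Lem:Str} and a continuity argument give $\|w\|_X\les e$. This proves the first claim.

With $G=\NN(u+w)-\NN(u)$, we have
\[
\dt\big(e^{2\g t}\|w\|_{H^1}^2\big)=2e^{2\g t}\Im\jb{P_{>N}G,w}_{H^1}.
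\]
Write $G=V_1w+V_2\cj w+G_1+G_2$, with $V_1,V_2$ as in \eqref{V}. Here $G_2$ is at least quadratic in $w$, while $G_1$ is linear in $w$ and each of its terms contains a factor $P_{>M}u$. By H\"older's inequality, $\|G_2\|_{L^1H^1}\le B^Ce^2$.

Proposition \ref{Prop:speed} gives $b_{M'}\le2\dl$ for $M'\ge M$. So $\|P_{>M}u\|_{L^4L^\infty}\le B^C\dl^{1/4}$ by \eqref{refined}. Hence $G_1$ and $\nb G_1$ are $O(B^C\dl^{1/4}e)$ in $L^1L^2$, except for the terms of the form $(\nb P_{>M}u)(P_{\le M}u)^3w$. By \eqref{refined}, these are bounded in $L^1L^2$ by
\[
R^CM^{\frac32}\|w\|_{L^1L^\infty}\lea M^{\frac32}\big(N'^{\frac12}\|P_{\le N'}w\|_{L^\infty H^1}+N'^{-\frac16}B^Ce\big).
\]

The potential $V_1$ is real and has frequencies at most $N/8$, and $\|[P_{>N},V_1]\|_{L^2\to L^2}\les N^{-1}\|\nb V_1\|_\infty$. Therefore
\[
|\Im\jb{P_{>N}(V_1w),w}_{H^1}|\les N^{-1}\|\nb V_1\|_\infty e^2\lea M^4N^{-1}e^2 .
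\]
Finally, by Lemma \ref{Lem:osc} and \eqref{Vbd}, the primitive of $S(-t)P_{>N}(V_2\cj w)$ is $O(B^CM^7N^{-1/6}e)$ in $L^\infty H^1$. The function $e^{2\g t}S(-t)w$ has total variation $O(B^Ce)$ in $H^1$. An integration by parts in time bounds the contribution of $V_2\cj w$ by $B^CM^7N^{-1/6}e^2$.
\end{proof}

\section{Proof of unique ergodicity}\label{SEC:Th}

\subsection{Existence of an invariant measure and irreducibility}
Let $\EE(u)=\frac12\|u\|_{H^1}^2+\frac16\|u\|_6^6$.

\begin{lemma}\label{Lem:en}
Solutions of \eqref{SNLS} are global. For $p\ge1$ and $t\ge0$,
\begin{equation}\label{mom}
\E\,\EE(u(t))^p\le e^{-\g t}\EE(u_0)^p+C_p,\qquad\E\sup_{0\le t'\le1}\EE(u(t'))^p\le C_p\big(1+\EE(u_0)^p\big).
\end{equation}
\end{lemma}

\begin{proof}
Lemmas \ref{Lem:sconv} and \ref{Lem:loc} give a maximal solution. By Proposition \ref{Prop:st}, it extends as long as its $H^1$-norm is bounded. We apply It\^o's formula to $\EE(P_{\le N}u)$ and let $N\to\infty$, which is allowed since $\NN(u)$ is locally in $L^1H^1$. This gives
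\[
d\EE\le\big(-2\g\EE+C(1+\EE^{\frac23})\big)dt+d\mathfrak m,\qquad d\jb{\mathfrak m}\le C(1+\EE^{\frac53})dt,
\]
with a local martingale $\mathfrak m$. Now apply It\^o's formula to $(1+\EE)^p$ and the Burkholder-Davis-Gundy inequality, up to the exit times from balls of $H^1$, as in \cite{CM19,LOT24}. The bounds are uniform in the radius. They give global existence and \eqref{mom}.
\end{proof}

The solution depends continuously on $(u_0,\Psi)$, so it defines a Feller Markov process on $H^1$. We denote its semigroup by $\mathcal P_t$.

\begin{lemma}\label{Lem:inv}
\textup{(i)} There is an invariant probability measure $\mu$ on $H^1$ with moments of all orders.

\noindent\textup{(ii)} For every $R_0>0$ and every open ball $O\subset H^1$, there is an integer $T\ge1$ such that
$\inf_{\|u_0\|_{H^1}\le R_0}\mathcal P_T(u_0,O)>0$.
\end{lemma}

\begin{proof}
(i) Two solutions driven by the same noise satisfy
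\[
\|u(t)-u'(t)\|_2\le\|u_0-u_0'\|_2\exp\Big(C\int_0^t\|u\|_\infty^4+\|u'\|_\infty^4\Big).
\]
By \eqref{mom} and Proposition \ref{Prop:st}, the integral is bounded in probability, uniformly for data in a ball of $H^1$. Hence, if $\varphi$ is bounded and continuous on $L^2$, then $\mathcal P_t\varphi$ is continuous for the $L^2$-topology on each closed ball of $H^1$. These balls are compact in $L^2$. By \eqref{mom}, the measures $\frac1T\int_0^T\mathcal P_t(0,\cdot)dt$ have uniformly bounded moments in $H^1$. So a subsequence converges weakly on $L^2$ to a measure $\mu$ with all moments in $H^1$. By the uniform tail bound, we may pass to the limit in the integral of $\mathcal P_t\varphi$. Thus $\mu$ is invariant.

(ii) The law of $\Psi$ is a centered Gaussian measure on the separable space $C([0,T];H^1\cap C(\T^3))$. Its support contains its Cameron-Martin space. Choose a trigonometric polynomial $u_1\in O$. The path $tu_1$ solves \eqref{SNLS} on $[0,1]$ with $\phi\xi$ replaced by a trigonometric polynomial that is smooth in time. As no $\phi_n$ vanishes, this force is a Cameron-Martin direction. By Lemma \ref{Lem:loc}\,(ii), there is $r>0$ such that $\mathcal P_1(\cdot,O)$ is bounded below on $\{\|u_0\|_{H^1}\le r\}$.

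Without noise, $\EE(u(t))\le e^{-2\g t}\EE(u_0)$. So there is an integer $T'$ such that all noiseless solutions with $\|u_0\|_{H^1}\le R_0$ satisfy $\|u(T')\|_{H^1}\le r/2$. By Proposition \ref{Prop:st}, they are uniformly bounded in $Y([0,T'])$. Lemma \ref{Lem:loc}\,(ii) then shows that $\|u(T')\|_{H^1}\le r$ whenever $\Psi$ is small in $Y([0,T'])$, and this event has positive probability. Take $T=T'+1$.
\end{proof}

\subsection{The frequency scale of a stationary solution}
Let $u$ be a solution. On $[j,j+1]$, write $u=v_j+\Psi_j$, where $\Psi_j$ is the stochastic convolution started at time $j$. Then \eqref{H} holds on this interval with
\[
R_j=2+\|v_j\|_{L^\infty([j,j+1];H^1)}+\|\Psi_j\|_{Z([j,j+1])}.
\]
Let $B_j=\exp(R_j^C)$ be the corresponding value of $B$. Fix $C_0$ large, and define
\begin{gather*}
D_j=\sup_{k\ge0}\big(R_{j+k}^{C_0}-\tfrac{\g k}2\big),\qquad\dl_j=e^{-D_j},\qquad
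K_j=\min\{K:\Phi_K(u(j))\le\dl_j\}.
\end{gather*}
Let $M_j$ be the smallest dyadic number not less than $K_j\exp(D_j^3)$. These variables depend on the future of the noise. This is harmless, because the control constructed below does not use them.

\begin{proposition}\label{Prop:temp}
For $\mu$-almost every $u_0$, we have $\log(M_jB_j)=o(j)$ almost surely.
\end{proposition}

\begin{proof}
Let $u_0$ have law $\mu$ and be independent of $W$. Then all the sequences above are stationary. By Lemmas \ref{Lem:sconv} and \ref{Lem:en}, $R_j$ has moments of all orders, and so does $D_j$ by a union bound. In particular $D_j^3=o(j)$ almost surely, and $K_j$ is finite by \eqref{Phi}.

By definition, $\dl_j\le\exp(-R_j^{C_0})$ and $\dl_{j+1}\ge e^{-\g/2}\dl_j$. Proposition \ref{Prop:speed} and \eqref{Phi} give
\[
\Phi_{M_j}(u(j+1))\le e^{-\g}\dl_j+\dl_j^{\frac32}+CR_jM_j^{1-s}\le e^{-\frac\g2}\dl_j\le\dl_{j+1},
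\]
as $C_0$ is large. Thus $K_{j+1}\le M_j$, and so
\[
\log K_{j+1}-\log K_j\le D_j^3+1 .
\]
The left-hand side is a stationary sequence with integrable positive part. By Birkhoff's theorem, $j^{-1}\log K_j$ converges almost surely in $[-\infty,\infty)$. It tends to $0$ in probability, because $K_j$ has the law of $K_0$. Hence $\log K_j=o(j)$ almost surely. Since $\log B_j\le D_j$, the claim follows by Fubini's theorem.
\end{proof}

\subsection{Asymptotic coupling}

\begin{proposition}\label{Prop:coup}
For $\mu$-almost every $u_*$ and every $\eps_0>0$, there is $r>0$ with the following property. Let $u$ be the solution starting from $u_*$, and let $\|u_0-u_*\|_{H^1}<r$. Then there is a process $\widetilde u$ on the same probability space such that

\noindent\textup{(a)} the law of $\widetilde u$ is within $C\eps_0$, in total variation, of the law of the solution starting from $u_0$;

\noindent\textup{(b)} with probability at least $1-\eps_0$, $\|\widetilde u(t)-u(t)\|_{H^1}\to0$ as $t\to\infty$.
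\end{proposition}

\begin{proof}
Take $u_*$ as in Proposition \ref{Prop:temp}. Let $\kappa=\frac\g{8(\sigma+1)}$, let $N_j$ be the largest dyadic number not exceeding $e^{\kappa j}$, and put $N(t)=N_j$ on $[j,j+1)$. Let $w$ be the maximal solution of \eqref{diff} with $w(0)=u_0-u_*$. It is adapted, and $u+w$ solves \eqref{SNLS} with the additional force
\[
h=-P_{\le N(t)}\big(\NN(u+w)-\NN(u)\big).
\]
Let $\tau$ be the first time at which $\int_0^t\|\phi^{-1}h\|_2^2dt'\ge\eps_0^2$ or $\|w\|_{L^4([0,t];L^\infty)}\ge1$. By Lemma \ref{Lem:loc}\,(iii), $w$ exists up to time $\tau$. Let $\widetilde u$ be the solution starting from $u_0$ and driven by
\[
\widetilde W(t)=W(t)+\int_0^{t\wedge\tau}\phi^{-1}h\,dt'.
\]
The shift has Cameron-Martin norm at most $\eps_0$. By Girsanov's theorem and Pinsker's inequality, the laws of $\widetilde W$ and $W$ are within $C\eps_0$ in total variation. This proves (a). By pathwise uniqueness, $\widetilde u=u+w$ up to time $\tau$.

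We turn to (b). Fix $\eps>0$ small in terms of $\kappa$. By Proposition \ref{Prop:temp}, there are $j_0$ and $A$ such that the event
\[
\Omega_0=\{M_jB_j\le e^{\eps j}\text{ for all }j\ge j_0\}\cap\{\|u\|_{Y([0,j_0])}\le A\}
\]
has probability at least $1-\eps_0$. We may take $j_0$ as large as we wish. Let $\rho\in(0,1)$ and $\rho_j=\rho e^{-\g j/4}$. We claim that, if $r$ is small enough, then on $\Omega_0$
\begin{equation}\label{decay}
\|w(j)\|_{H^1}\le\rho_j\qquad\text{and}\qquad\|w\|_{L^\infty([j,j+1];H^1)}\le2\rho_j\qquad\text{for all }j\ge0.
\end{equation}

By Lemma \ref{Lem:loc}\,(iii), we can choose $r$ so that $\|w\|_{Y([0,j_0])}\le\rho_{j_0}$. Let $j\ge j_0$, and suppose that the first bound in \eqref{decay} holds up to the index $j$. Put $j'=\lfloor j/2\rfloor$ and $N'=N_{j'}/2$. After time $j'$ we have $\LL P_{\le N'}w=0$. Hence, on $[j,j+1]$,
\[
\|P_{\le N'}w\|_{H^1}\les e^{-\g(j-j')}\rho_{j'}\les e^{-\frac{3\g j}8}\rho_j .
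\]
We apply Lemma \ref{Lem:FP} on $[j,j+t]$, for $t\le1$, as long as $\|w\|_{H^1}\le2\rho_j$. Its hypotheses hold because $\eps$ is small and $j_0$ is large. We obtain
\[
e^{2\g t}\|w(j+t)\|_{H^1}^2\le\rho_j^2\Big(1+4B_j^C\dl_j^{\frac14}+Ce^{C\eps j}\big(e^{-\frac{\g j}4}+e^{-\frac{\kappa j}{12}}+e^{\frac{\kappa j}4-\frac{3\g j}8}\big)\Big).
\]
The term $4B_j^C\dl_j^{1/4}$ is at most $\frac12\min(1,\g)$, since $C_0$ is large. So is the last term, by the choice of $\eps$ and $j_0$. The right-hand side is therefore at most $(1+\min(1,\g))\rho_j^2$. Lemma \ref{Lem:FP} also bounds $\|w\|_X$, so $w$ extends. By continuity, the second bound in \eqref{decay} holds. At $t=1$ we get
\[
\|w(j+1)\|_{H^1}^2\le e^{-2\g}(1+\g)\rho_j^2\le\rho_{j+1}^2 .
\]
This proves \eqref{decay}.

By \eqref{noise} and the embedding $L^{6/5}\subset H^{-1}$, on $[j,j+1]$ we have
\[
\|\phi^{-1}h\|_2\les N_j^{\sigma+1}(1+\|u\|_{H^1})^4\|w\|_{H^1}\les\rho\,e^{-\frac{\g j}8}(1+\|u\|_{H^1})^4 .
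\]
For $j\ge j_0$ we also have $\|u\|_{H^1}\le e^{\eps j}$ and $\|w\|_{L^4([j,j+1];L^\infty)}\les e^{C\eps j}\rho_j$. Thus, on $\Omega_0$, both quantities in the definition of $\tau$ stay below a constant times $\rho$. If $\rho$ is small, then $\tau=\infty$ on $\Omega_0$, and (b) follows from \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th}]
Global well-posedness and the existence of $\mu$ were proved in Lemmas \ref{Lem:en} and \ref{Lem:inv}. The measure $\mu$ has full support by Lemma \ref{Lem:inv}\,(ii) and invariance.

Fix $u_*$, $\eps_0$ and $r$ as in Proposition \ref{Prop:coup}, and let $O$ be the ball of radius $r$ around $u_*$. Let $\varphi$ be bounded and Lipschitz on $H^1$, with $|\varphi|\le1$. By (a) and (b),
\begin{equation}\label{near}
\limsup_{t\to\infty}|\mathcal P_t\varphi(u_0)-\mathcal P_t\varphi(u_0')|\le C\eps_0\qquad\text{for }u_0,u_0'\in O.
\end{equation}
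Now take arbitrary $u_0,u_0'\in H^1$ and two independent solutions starting from them. By \eqref{mom} with $p=1$, there is $R_0$ such that, for every integer $T\ge1$, both solutions lie in the ball of radius $R_0$ at infinitely many common multiples of $T$, almost surely. Take $T$ from Lemma \ref{Lem:inv}\,(ii). After each such visit, both solutions are in $O$ a time $T$ later with probability bounded below. Hence they almost surely lie in $O$ at some common integer time. The Markov property at the first such time and Fatou's lemma extend \eqref{near} to all $u_0,u_0'\in H^1$.

As $\eps_0$ is arbitrary, $\mathcal P_t\varphi(u_0)-\mathcal P_t\varphi(u_0')\to0$. Integrating in $u_0'$ against $\mu$ gives $\mathcal P_t\varphi(u_0)\to\int\varphi\,d\mu$. This proves (ii). Integrating in $u_0$ against any invariant probability measure shows that this measure equals $\mu$. This proves (i).

Let $\mathcal G$ be the set of paths whose empirical measures converge to $\mu$. It is invariant under time shifts and under perturbations that tend to $0$ in $H^1$. Being unique, $\mu$ is ergodic. So we can choose $u_*$ in Proposition \ref{Prop:coup} such that the solution starting from $u_*$ lies in $\mathcal G$ almost surely. By (a) and (b), every solution starting in $O$ then lies in $\mathcal G$ with probability at least $1-C\eps_0$. Since every solution visits $O$ almost surely, the same bound holds for all $u_0\in H^1$. Letting $\eps_0\to0$ proves (iii).
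\end{proof}

\end{document}
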